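\documentclass[letterpaper,leqno,11pt,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[height=9.6in,width=5.95in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\aip}{\mathcal{A}_2}
\newcommand{\ct}{\mathcal{T}}
\newcommand{\cm}{\mathcal{M}}
\newcommand{\cl}{\mathcal{L}}
\newcommand{\cf}{\mathcal{F}}
\newcommand{\ce}{\mathcal{E}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sj}{\mathsf{j}}
\newcommand{\p}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator*{\argmax}{arg\,max}
\numberwithin{equation}{section}

\begin{document}

\title[Universality of the endpoint distribution]{Universality of the endpoint distribution of directed polymers in $1+1$ dimensions}
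\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, at every positive temperature and for every log-concave weight distribution which is bounded below, the endpoint of the nearest-neighbor directed polymer, divided by a constant times $n^{2/3}$, converges to the argmax of the Airy$_2$ process minus a parabola. The limiting free energy is twice differentiable with nonzero curvature, and in every direction the fluctuations converge to the directed landscape.
\end{abstract}

\maketitle

\section{Introduction}

Let $\{w(i,j)\}$ be independent identically distributed weights and let $\beta>0$. The \emph{directed polymer} is the probability measure
\[\mathbf P^w_{n,\beta}(\pi)=\frac1{Z_n}\,e^{\beta\sum_{i=0}^nw(i,\pi(i))}\]
on nearest-neighbor walks $\pi$ in $\zz$ which start at $0$ and have length $n$. Let $\aip$ be the Airy$_2$ process and put
\[\ct=\argmax_{t\in\rr}\{\aip(t)-t^2\},\qquad\cm=\max_{t\in\rr}\{\aip(t)-t^2\}.\]
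The maximizer is unique \cite{CH,MFQR}, and it is the limit of the endpoint in geometric last passage percolation \cite{J}. Moreno Flores, Quastel and Remenik \cite{MFQR} computed the joint density of $\ct$ and $\cm$. They also stated the conjecture which gives that formula its importance: for any $\beta>0$ and any weights with light enough tails, $cn^{-2/3}\pi(n)$ converges to $\ct$ for a suitable constant $c$.

We prove this under the following assumption:
\begin{equation}\label{eq:ass}
\text{$w$ has a log-concave density and is bounded below.}
\end{equation}
Uniform, exponential and truncated Gaussian weights are examples.

\begin{thm}\label{thm:end}
Assume \eqref{eq:ass} and let $\beta\in(0,\infty)$. There are constants $c_1\in\rr$ and $c_2,c_3>0$ such that, under the joint law of the weights and the path,
\[\Big(c_3n^{-2/3}\pi(n),\ \frac{\log Z_n-c_1n}{c_2n^{1/3}}\Big)\longrightarrow(\ct,\cm)\quad\text{in distribution.}\]
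\end{thm}

This follows from a statement about all directions. Rotate the lattice, so that paths go up and right in $\zz^2$, and write $\omega=\beta w+\text{const}\ge0$ for the weights. We call the vertical coordinate time. For $s<t$ let
\[L(x,s;y,t)=\log\sum_{\pi:(x,s)\to(y,t-1)}e^{\sum_{p\in\pi}\omega(p)},\qquad
h^\la_N(x,t)=\log\sum_ye^{L(x,t;y,N)+\la y},\]
and $h_N^\la=h_N^\la(0,0)$. We call $\la$ the \emph{slope} and $N$ the \emph{horizon}. For $\la<-\ee\omega$ the limit $\Lambda(\la)=\lim_N\ee h^\la_N/N$ is finite and convex.

\begin{thm}\label{thm:dl}
Assume \eqref{eq:ass}. Then $\Lambda$ is $C^2$ and $\Lambda''>0$ on $(-\infty,-\ee\omega)$. For each $\la$ in this interval there is $\sigma>0$ with the following property. Put $\chi=(\sigma^4\Lambda''(\la)/2)^{1/3}$, $\xi=2\chi^2/\sigma^2$ and $x_s=\lfloor\Lambda'(\la)ns+\xi n^{2/3}x\rfloor$. Then
\[\frac{L(x_s,\lfloor ns\rfloor;y_t,\lfloor nt\rfloor)+\la(y_t-x_s)-n(t-s)\Lambda(\la)}{\chi n^{1/3}}\]
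converges in distribution, uniformly on compact subsets of $\{s<t\}$, to the directed landscape of \cite{DOV}.
\end{thm}

Here $\sigma^2$ is the diffusivity of the spatial increments of $h^\la_N$. The constants $\chi$ and $\xi$ are those predicted by KPZ scaling theory \cite{KMH}.

At fixed positive temperature such limits were known for exactly solvable polymers. For the continuum polymer see \cite{ACQ,QS,V,W}, and \cite{DZhu} for its endpoint; for the log-gamma polymer of \cite{S} see \cite{Z}. For general weights, Tracy-Widom limits were known when $\beta$ tends to zero as a suitable power of $n$ \cite{KQ,Ran}, beyond the weak noise regime of \cite{AKQ}. At zero temperature, differentiability of the shape function for general weights was proved in \cite{JRS}. Moreover, preliminary preprints of Armstrong and of Bou-Rabee, Yang and Zhang (December 2026) report convergence to the directed landscape for first and last passage percolation under assumptions on the weights, in one case by way of a Brownian limit for Busemann increments. We know those preprints only through the account in \cite{KSZ}. We do not use them, and there may be overlap in method.

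The proof has three parts. In Section \ref{sec:incr} we show that spatial increments are at most diffusive, and we express their covariance with any observable as an area, which is produced where two polymers merge. In Sections \ref{sec:scale} and \ref{sec:mix} we show that the mean of this area does not depend on the macroscopic picture. This gives a Gaussian integration by parts formula with a summable error, from which Section \ref{sec:brown} deduces Brownian increments and the curvature of $\Lambda$. In Section \ref{sec:ident} we show that invariance of Brownian motion makes the Fredholm determinants of the KPZ fixed point into martingales. Exact formulas enter only there.

Several ideas come from elsewhere. The interplay of variance and exit point follows \cite{BCS}, and the variance lower bounds follow \cite{WA,NP}. The use of the BK inequality to force coalescence is from \cite{BHS}. Coupling across scales near a special point is modelled on critical percolation \cite{K,GPS}. The Gaussian approximation is Stein's method, and Lemma \ref{lem:eigen} is a form of the identity of \cite{Rai,EJS}.

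We do not reach the full class of weights in the conjecture of \cite{MFQR}, which asks only for $\ee w_+^5<\infty$. Assumption \eqref{eq:ass} is used in an essential way in \eqref{eq:dens} and in Proposition \ref{prop:gamma}.

\section{Increments of the free energy}\label{sec:incr}

Slopes stay in a compact subset of $(-\infty,-\ee\omega)$, on which all constants are uniform. We write $a\oplus b=\log(e^a+e^b)$ and $\|X\|_\psi=\inf\{u:\ee e^{|X|/u}\le2\}$. The \emph{free energy} of a set of paths is the logarithm of its total weight. For small $\theta>0$, subadditivity of $u^\theta$ gives $\ee e^{\theta h^\la_N}\le C^N$. By Jensen's inequality $\ee h^\la_N$ is superadditive, so $\ee h_N^\la\le N\Lambda(\la)$.

We will use three standard facts. First, for $x<x'$, $y<y'$ and fixed times, let
\[Q([x,x']\times[y,y'])=L(x,y)+L(x',y')-L(x,y')-L(x',y).\]
By the Lindstr\"om-Gessel-Viennot lemma, $1-e^{-Q}$ is the probability that independent polymers $x\to y$ and $x'\to y'$ are disjoint. So $Q\ge0$, and $h^\la_N-h^{\la'}_N$ increases in $x$ if $\la>\la'$. Also, let $g$ be the free energy with some terminal data, and suppose that the polymer from $x'$ is to the left of $y$ at the later time with probability at least $p$. Then
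\begin{equation}\label{eq:comp}
g(x')-g(x)\le L(x',y)-L(x,y)+\log(1/p).
\end{equation}
There is a symmetric lower bound.

Second, increasing functions of the weights are positively correlated (Harris' inequality).

Third, a free energy $Y$, or a maximum of free energies, is a convex function of the weights. By Pr\'ekopa's theorem \cite{P}, $\log\pp(Y\le u)$ is concave. Hence
\begin{equation}\label{eq:dens}
\pp(Y\le u)\ge p\quad\Longrightarrow\quad\text{$Y$ has density at most $d^{-1}\log(1/p)$ on $[u+d,\infty)$.}
\end{equation}

\begin{prop}\label{prop:gamma}
Let $\alpha=-\la$. For all $N,x\ge1$ and $\theta<1/\alpha$,
\[\ee\exp\big(\theta[h_N^\la(0,0)-h_N^\la(x,0)]\big)\le(1-\theta\alpha)^{-x}.\]
\end{prop}

\begin{proof}
The function $G=h^\la_N$ solves $G(z,t)=\omega(z,t)+G(z+1,t)\oplus G(z,t+1)$. Restrict the paths to $z\le R$, and let $G^s$ be the solution with terminal data $s-\alpha z$, for $0\le s\le\alpha$. Round the weights and the operation $\oplus$ up to a mesh $\ep$ which divides $\alpha$, and take $\ep$ as the unit. By log-concavity, $r(k)=\pp(\omega=k\,|\,\omega\ge k)$ is nondecreasing (we set $r=1$ beyond the support).

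We couple the $G^s$ in two ways. In the first they use the same weights. In the second we take independent uniform variables $U(t,k)$, and at every site of row $t$ we replace the map $m\mapsto m+\omega$ by
\[\Theta_t(m)=\min\{k>m:U(t,k)\le r(k-m)\}.\]
This map is nondecreasing. Successive sites of a row read disjoint stretches of $U(t,\cdot)$, so each $G^s$ has the right law. The maps do not depend on $z$, and therefore $G^\alpha(z,t)$ equals the value of $G^0(z-1,t)$ computed with $R-1$ in place of $R$.

In either coupling we join $G^0$ to $G^\alpha$ by a lattice path which raises one coordinate by one at each step. Start with the coordinate $s$, and add the sites in the order in which they are computed. Suppose that an old step $\zeta\to\zeta'$ changes the input of the new site from $m$ to $m'$, and let $\Theta$ be the map at that site. We perform the old step with the new coordinate equal to $\Theta(m)$, and then raise the new coordinate to $\Theta(m')$.

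We claim that any given step occurs with the same probability in both couplings. We also claim that, in the second coupling, its occurrence depends on the current row $U(t,\cdot)$ only up to the last coordinate of its lower endpoint. Indeed, a new step with last coordinate $k$ occurs when an old step occurs and either $\Theta(m)=k$ or $\Theta(m)\le k<\Theta(m')$. These two events use $U(t,\cdot)$ only on $(m,k]$, and $m$ is at least the previous value in the row. So they are independent of the old step. By monotonicity their probabilities depend only on the law of $\omega$. Both claims follow by induction.

Let $\Phi$ be convex with $\Phi'$ bounded and Lipschitz, and let $Y_x=G^0(0,0)-G^0(x,0)$. Sum $\ep\Phi'(G(0,0)-G(x,0))$ over the steps which raise $G(0,0)$. In the first coupling the path stays within $\ep$ of the line $G^0+s$, so the sum has mean $\alpha\ee\Phi'(Y_x)+O(\ep)$. In the second, $G(x,0)\le G^\alpha(x,0)$ along the path, so the sum is at least
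\[\Phi\big(G^\alpha(0,0)-G^\alpha(x,0)\big)-\Phi\big(G^0(0,0)-G^\alpha(x,0)\big)-O(\ep).\]
The variable $G^0(x-1,0)-G^\alpha(x,0)$ is nonnegative, and its mean vanishes as $\ep\to0$ and then $R\to\infty$. Therefore $\ee\Phi(Y_x)-\ee\Phi(Y_{x-1})\le\alpha\ee\Phi'(Y_x)$. Take $\Phi(u)=e^{\theta u}$ for $u\geq0$. If $\theta>0$, continue it linearly beyond a large level, which keeps $\Phi'\le\theta\Phi$.
\end{proof}

Put $S^\la_N(x)=h^\la_N(x,0)-h^\la_N(0,0)-\la x$, a centered process with stationary increments. The proposition and chaining give, uniformly in $N$ and $\eta\le1$,
\begin{equation}\label{eq:incr}
\pp(|S^\la_N(x)|>u)\le2e^{-c\min(u,\,u^2/|x|)},\qquad\big\|\sup_x\big(|S^\la_N(x)|-\eta|x|\big)\big\|_\psi\le C/\eta,
\end{equation}
together with the corresponding H\"older bounds of exponent $2/5$ after diffusive scaling.

We turn to the area formula. Let $g=h^\la_N$ and $g'(z,t)=g(z+r,t)+\text{const}$, with $r\ge0$. Then $g'$ solves the same recursion with the weights $\omega'(z,t)=\omega(z+r,t)$. Fix sources $x_1,\dots,x_m$ at time $0$, and let $f_i(z,t)=L(x_i,0;z,t)$. A profile $\varphi$ at time $t$ determines a point $F\in\rr^m$ by $F_i=\log\sum_ze^{f_i(z,t)+\varphi(z)}$. Change $\varphi$ from $g(\cdot,t)$ to $g'(\cdot,t)$ one site at a time, from right to left, moving each value continuously. The resulting curve $\Gamma_t$ in $\rr^m$ is the \emph{sweep} at time $t$. Note that $\Gamma_0$ is a staircase, along which the coordinates move one at a time.

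For $p=(z,t)$ let $F^p(u,v)$ be the point obtained from the following profile. It equals $g'$ to the right of $z$ and $v$ at $z$. To the left of $z$ it is computed from $g(\cdot,t+1)$ by the recursion, as if the value at $z$ were $u$. Then
\[e^{F_i^p(u,v)}=R_i+l_ie^u+b_ie^v,\]
where $l_i$ and $b_i$ are the partition functions of paths from $x_i$ which enter $p$ from the left and from below. The Jacobian of $(F^p_i,F^p_j)$ has the sign of $x_j-x_i$, and its absolute value is
\begin{equation}\label{eq:jac}
K^p_{ij}(u,v)=|l_ib_j-l_jb_i|\,e^{u+v-F^p_i-F^p_j}.
\end{equation}
Let $\triangle_p$ be the triangle with vertices $(X,X)$, $(X,Y)$, $(Y,Y)$, where $X=g(p)$ and $Y=g'(p)$.

\begin{prop}\label{prop:area}
If $\Phi$ is $C^1$ with bounded gradient and $s<t$, then
\begin{equation}\label{eq:area}
\ee\int_{\Gamma_s}\Phi\,dF_i-\ee\int_{\Gamma_t}\Phi\,dF_i
=\sum_j\sgn(x_j-x_i)\sum_{p\in\zz\times[s,t)}\ee\iint_{\triangle_p}\p_j\Phi(F^p)\,K^p_{ij}\,du\,dv .
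\end{equation}
The same holds conditionally on the weights outside the rows $[s,t)$. For $r=0$ it holds without expectations.
\end{prop}

\begin{proof}
We may take $t=s+1$. Sums over $z$ converge because the polymer measures have exponential tails. By Stokes' theorem, the term of $p=(z,s)$ on the right is the integral of $\Phi\,dF_i$ along the clockwise loop $(X,X)\to(X,Y)\to(Y,Y)\to(X,X)$. The first sides of these loops make up $\Gamma_s$.

Put $M_z=\omega(z,s)+g'(z+1,s)\oplus g(z,s+1)$. The second side at $z$ has the same image as the diagonal segment from $X$ to $M_{z-1}$ at $z-1$. So it cancels part of the third side there. What remains is minus the sum over $z$ of the diagonal segments from $M_z$ to $Y$.

Split such a segment at $Y^*=\omega(z,s)+g'(z+1,s)\oplus g'(z,s+1)$. The part from $Y^*$ to $Y$ is reversed when $\omega(p)$ and $\omega'(p)$ are exchanged, and $F^p$ depends on neither. So it contributes zero. The part from $M_z$ to $Y^*$ is the piece of $\Gamma_{s+1}$ at $z$, computed with the weights $\omega$ up to $z$ and $\omega'$ beyond $z$ in row $s$. These weights are again independent with the same law, and they are independent of all the other rows.
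\end{proof}

\begin{lem}\label{lem:low}
For $x\ge1$, $\Var S^\la_N(x+1)-\Var S^\la_N(x)$ is at least $c$ times the annealed probability that independent polymers from $0$ and $x$, with slope $\la$ and horizon $N$, meet.
\end{lem}

\begin{proof}
Take sources $0$ and $x$, $g'=g(\cdot+1,\cdot)-\la$, $i=2$ and $\Phi=F_2-F_1-\la x$. Then $\Gamma_N$ is a single point, and \eqref{eq:area} says that the difference of the variances is $2\sum_p\ee\iint_{\triangle_p}K^p_{12}$.

The probability that the polymers first meet at $p$ is $\mathcal J_p=(l_1b_2-l_2b_1)e^{2X-g(0,0)-g(x,0)}$. Since $g'\le g+|\la|$, we have $K^p_{12}\ge c\mathcal J_p$ within distance $1$ of $(X,X)$. Given the other weights, the event $|X-Y|\le\ep$ confines $\omega(p)$ to an interval of length $2\ep$ in $[0,|\la|+1]$. As $\omega(p)$ ranges over a bounded set, $\mathcal J_p$ changes by a bounded factor. So $\ee[\mathcal J_p;|X-Y|\le\ep]\le C\ep\,\ee\mathcal J_p$, and a small $\ep$ gives the claim.
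\end{proof}

\section{The natural scale}\label{sec:scale}

Let $\nu$ be the measure $\Lambda''$. We show in Lemma \ref{lem:doub} that $\nu$ is locally doubling, so that $\Lambda$ is $C^1$. Fix $\la_0$. From now on we replace $L$ by $L+\la_0(y-x)-(t-s)\Lambda(\la_0)$ and $x$ by $x-\Lambda'(\la_0)t$, and we measure slopes from $\la_0$.

Let $\tau(\delta)$ be the first power of two above $K_0\delta^2/\nu([-1/\delta,1/\delta])$, where $K_0$ is a large constant. To work \emph{at scale $\delta$} means to measure free energies in units of $\delta$, distances in units of $\delta^2$, and time in units of $\tau(\delta)$. In these units let $\varrho(r)$ be the slope at which $\Lambda'=r\vee1$. Doubling gives an $a>0$ such that $\varrho(1)\asymp1$ and, for $M,r\ge1$,
\begin{equation}\label{eq:tau}
cM^{2+a}\le\frac{\tau(M\delta)}{\tau(\delta)}\le CM^{1/a},\qquad cM^a\le\frac{\varrho(Mr)}{\varrho(r)}\le CM^{1/a}\quad(Mr\le\delta^a).
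\end{equation}

We will not display the rounding of coordinates. Only polynomially many sites will matter, so a sum over positions may be replaced by its largest term at the cost of a logarithmic error in the unscaled free energy. We mention these errors only where they compete with something.

\begin{prop}\label{prop:apr}
The following hold at all large scales $\delta$, with uniform constants.
\begin{enumerate}[label=(\alph*)]
\item The variable $\Xi=\sup_{0\le s<t\le2,\,x,y}\big(L(x,s;y,t)+2|y-x|-|x|\big)$ satisfies $\|\Xi_+\|_\psi\le C$. For fixed $V\ge1$,
\[\ee\exp\Big(cV\sup_{t\le1,\,|x|\le1,\,y}\big(L(x,0;y,t)+V|y|\big)\Big)\le e^{C\tau(\delta)/\tau(\delta/V)}.\]
\item Consider a slab with duration in $[\frac12,2]$, and let $1\le r\le\delta^a$. The following event $\ce(r)$ has probability at least $1-Ce^{-r^c}$. For $x,x',y,y'\in[-r,r]$ and $d=|x-x'|+|y-y'|$,
\begin{gather*}
-Cr\varrho(r)\le L(x,y)\le r-c|y-x|\varrho(|y-x|),\\
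|L(x,y)-L(x',y')|\le C\varrho(r)d+\varrho(r)^{1/2}d^{2/5},
\end{gather*}
and half of the weight of the paths $x\to y$ stays in $[-r^C,r^C]$.
\item There are $c_0>0$ and $|d_0|\le C$ with
\[\pp\Big(\max_{|x|\le c_0}h^0_1(x,0)\le-c_0\Big)\ge c_0,\qquad\pp\big(L(0,0;d_0,1)\ge c_0\big)\ge c_0 .\]
\end{enumerate}
\end{prop}

The proof is in Appendix \ref{sec:tech}. We use it now to build environments which steer polymers.

Fix $U\ge2$. The \emph{range} of a path in a slab is its largest distance from its starting point. A slab is \emph{plain}, with precision $\ep$, if two conditions hold. First, for all $x$ and $R\ge0$, the paths from $x$ with range at least $R$ have free energy at most $\ep(1+|x|)-R/\ep$. Second, for $|x|\le2U$, the paths $x\to x$ with range at most $\ep$ have free energy at least $-\ep$. By (a) and (b) at a smaller scale, a thin enough slab is plain with probability close to one.

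A \emph{gate with gain $\gamma$} is a slab of duration at most $\ep$ in which the largest point-to-point free energy of paths contained in the \emph{window} $[-\ep,\ep]$ is within $\ep$ of $\gamma$. In addition, the first condition above must hold for all other paths, and the second for $1\le|x|\le2U$.

A \emph{neck} is a plain slab with an entrance interval and an exit interval inside $[-\ep,\ep]$, with the following property. On their product, $L\ge0$ and $Q$ is bounded in unscaled units. Here $L$ and $Q$ are computed with paths in $[-1,1]$.

\begin{lem}\label{lem:gate}
Given $\ep,H>0$ there is $p>0$ such that, at all large scales, the following hold. For each $\gamma\in[1,H]$ there is a duration for which a slab is a gate with gain $\gamma$ with probability at least $p$. There are a duration at most $\ep$ and intervals of length $p$ for which a slab is a neck with probability at least $p$.
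\end{lem}

\begin{proof}
Take a scale which is smaller by a factor $\eta$, and $k=\lceil2H/(c_0\eta)\rceil$ consecutive unit slabs of that scale. Their total duration is $O(H\eta)$. Condition the $i$th slab on the event that the paths $id_0\eta^2\to(i+1)d_0\eta^2$ with range at most $C\eta^2$ have free energy at least $c_0\eta$, up to a negligible error. These events are independent, they have probability at least $c$ each, and they depend only on a tube of width $O(H\eta)$.

By (a) and a union bound, with conditional probability tending to one as $\eta\to0$, every one of these slabs satisfies
\[L(x,s;y,t)\le\eta\log^2(1/\eta)(1+|x|)-|y-x|/\eta\]
for all $x,y,s,t$. This gives the required upper bound for paths which meet the tube and leave the window. Paths which avoid the tube see unconditioned weights. The gain of the first $i$ slabs grows by $o(1)$ at each step, and at the end it exceeds $H$. So for some $i$ it is within $\ep$ of $\gamma$ with conditional probability at least $1/(2k)$. These $i$ slabs form the gate.

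For the neck, work at a scale so small that a unit slab is plain with probability close to one. By (b) and (c) there is a rectangle $\mathcal R=[0,w]\times[d_0,d_0+w]$ such that $\min_{\mathcal R}L>c_0/2$ with probability at least $c_0/2$, while $\pp(\max_{\mathcal R}L>0)\le1-c_0$. Take $2k$ equally spaced points on its diagonal. Suppose that the first event holds, and that $Q\ge\log(4k)$, in unscaled units, between every two consecutive points. Then the $2k$ polymers are disjoint with probability at least $\frac12$. So we can fix the even paths in such a way that the odd polymers avoid them with probability at least $\frac12$. This exhibits $k$ disjoint occurrences of the increasing event $\max_{\mathcal R}L>0$, which has probability at most $(1-c_0)^k$ by the BK inequality \cite{BK}. For large $k$, one of the $2k-1$ small rectangles therefore gives a neck with probability at least $c/k$.
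\end{proof}

A \emph{lock} with gains $(\gamma,\gamma')$ is a gate, a neck and a gate in succession. The gates are so precise, and so placed, that their windows lie in the entrance and exit intervals of the neck. Paths which use both windows have free energy of the form $\mathsf u(x)+\mathsf v(y)$, up to a bounded unscaled error, and its maximum is $\gamma+\gamma'+O(\ep)$. Locks can be placed at any position.

Finally, a slab with duration in $[\frac12,2]$ is \emph{ordinary} if the paths from $x$ with range at least $R$ have free energy at most $C_1+|x|-100UR$, and the paths in $[-W,W]$ between any two points of $[-2U,2U]$ have free energy at least $-C_1$. This has probability at least $\frac12$ once $C_1$ and $W$ are large in terms of $U$.

All these events remain true when the weights outside $[-W,W]$ are lowered.

\section{The mean area}\label{sec:mix}

Fix a small $\epsilon>0$ and then a large $A$. Let $n$ be large and, in unscaled units, put
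\[r=n^{2-4\epsilon},\qquad\kappa=\sqrt r\log^2n,\qquad g=h^\la_N,\qquad g'=g(\cdot+r,\cdot)-\kappa .\]
An \emph{experiment} consists of a slope $|\la|\le1/n$, a horizon $N\in[n^A,n^{2A}]$, and two sources with $|x_i|\le n^{2+3\epsilon}$ and $x_2-x_1\ge n^{2+\epsilon}$. For a set $I$ of rows let
\[\sa(I)=\frac1{2\kappa^2}\sum_{p\in\zz\times I}\iint_{\triangle_p}K^p_{12},\qquad\sa=\sa([0,N)).\]
We put $K=\lfloor\sqrt{\log n}\rfloor$. We write $\epsilon_n$ for any quantity of size $O(e^{-cK})$, and $\ell$ for any power of $\log n$.

\begin{prop}\label{prop:mix}
There is a number $\bar a=\bar a(n,\la_0)$ such that $\ee[\Psi\,(\sa-\bar a)]=\epsilon_n$. This holds uniformly over experiments and over functions $|\Psi|\le1$ of $(g(x,0))_{|x|\le n^{2+3\epsilon}}$ which are $1/n$-Lipschitz in the uniform norm.
\end{prop}

The proof occupies this section. We discard events of probability $O(n^{-p})$ for every $p$ without comment. By \eqref{eq:incr} and Proposition \ref{prop:apr} we may then assume the following, at every scale between $\sqrt n$ and $n$ and at every relevant location. We have $\Xi\le\ell$, the events $\ce(R)$ hold for $R\ge\ell$, and the increments of $g$ over distance $d$ are at most $\ell(d^{2/5}+d^{3/5})+|\la|d$. Consequently nearly optimal paths move at most $\ell$ in unit time, and resampling a unit slab changes $g$ by at most $\ell$.

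In particular $g-2\kappa\le g'\le g$. Define $\sj(I)$ like $\sa(I)$, but with $g-2\kappa$ in place of $g'$. This enlarges $\triangle_p$ and lowers $F^p$ in \eqref{eq:jac}. So, after a negligible modification of $\sa$,
\[0\le\sa(I)\le\sj(I).\]
By the case $r=0$ of \eqref{eq:area}, $\sj([s,t))=\mathsf S_s-\mathsf S_t$, where $2\kappa^2\mathsf S_t$ is the area between the corresponding sweep and its chord. The quantity $\mathsf S_t$ is nonnegative and decreases from $\mathsf S_0=1$.

\subsection*{Deficits}
Let $F_i=g(x_i,0)$, let $d_i(x,t)=F_i-f_i(x,t)-g(x,t)\ge0$ be the \emph{deficit} of a point for source $i$, and let $D=f_2-f_1$. The function $D$ increases in $x$, and $d_1-d_2=D+F_1-F_2$. Put
\[e(t)=\min_x\big(d_1+d_2\big)(x,t),\qquad\Omega_t(y)=\max\big\{|d_1-d_2|(x,t):\min(d_1,d_2)(x,t)\le y\big\}.\]
The \emph{$i$-ancestor} of $(x,t)$ at time $s$ is the leftmost maximizer $x_i^*$ of $f_i(\cdot,s)+L(\cdot,s;x,t)$. It increases with $x$. Up to errors $O(\log n)$ we have $d_i(x_i^*,s)\le d_i(x,t)$ and $D(x_1^*,s)\le D(x,t)\le D(x_2^*,s)$. With the same errors, it follows that $e$ and $\Omega_t(y)$ decrease in time and that $e(t)\le\Omega_t(y)$. It also follows that, if $x$ attains $e(t)$,
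\begin{equation}\label{eq:drop}
e(s)-e(t)\le D(x_2^*,s)-D(x_1^*,s).
\end{equation}
If $e(t)\ge5\kappa$, the sweep for $g-2\kappa$ is within $O(\log n)$ of a staircase. It is always within $\Omega_t(3\kappa)+O(\log n)$ of its chord. Thus
\begin{equation}\label{eq:S}
e(t)\ge5\kappa\ \Rightarrow\ \mathsf S_t\ge1-n^{-1/2},\qquad\Omega_t(3\kappa)\le\ell\ \Rightarrow\ \mathsf S_t\le n^{-1/2}.
\end{equation}

Because the sources are far apart, $e(t)\ge n$ for $t\le2\tau(n)$. Apply Lemma \ref{lem:meet} with $\mu=n^{-1-6\epsilon}$. With probability $1-O(n^{-\epsilon})$ it gives $e(T)\le n^{1-2\epsilon}$ at a time $T=n^{C\epsilon}\tau(n)$. We consider only times up to $2T$.

\subsection*{Candidates and contacts}
Let $M$ be a large constant. \emph{Level} $k$ means scale $\delta_k=M^{-k}n$, and $\tau_k=\tau(\delta_k)$. Let $k_*$ be the last level with $\delta_k\ge n^{1-\epsilon}$. The \emph{grid} at a level has unit spacing in space and time. The time grids are nested, and we give them a common uniform random shift. At most $n^{C\epsilon}$ grid points are relevant. We write $\cf_I$ for the $\sigma$-field generated by the shift and by the weights outside the rows $I$. Let $\theta$ be $\log^3n$ or $\log^4n$, in unscaled units.

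Center coordinates at a point and work at level $k$. The \emph{block} at this point is the slab $[-1,1]$, and its \emph{box} is $[-W,W]\times[-1,1]$. Its \emph{data} are $f_1(\cdot,-1)$, $f_2(\cdot,-1)$ and $g(\cdot,1)$, normalized to vanish at $0$. Given $U$ and $U'$, and $W$ large in terms of them, the block is a \emph{candidate} if:
\begin{enumerate}[label=(\roman*)]
\item the data are at most $U(1+|x|)$, and have $2/5$-H\"older constant at most $U'$ on $[-2U,2U]$;
\item for both sources, the paths which avoid the box have free energy at most $U$, data included;
\item the \emph{gap} $D(U,-1)-D(-U,-1)$ is at least $\theta/2$ in unscaled units.
\end{enumerate}
This does not depend on the weights in the box. Given the data, (ii) is a decreasing event. So if $G$ is an event of the kind built in Section \ref{sec:scale}, Harris' inequality gives
\begin{equation}\label{eq:harris}
\pp(G,\text{ candidate}\mid\text{data, box})\ge\pp(G\mid\text{data, box})\,\pp(\text{candidate}\mid\text{data}).
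\end{equation}

\begin{lem}\label{lem:count}
For an interval $I$ of rows and any translate of the level $k$ grid, the expected number of candidates in $I$, given $\cf_I$, is at most
\[C\,\pp\big(e(t)\le C\delta_k\text{ and }\Omega_t(C\delta_k)\ge\theta/8\text{ for some }t\in I\ \big|\ \cf_I\big).\]
\end{lem}

\begin{proof}
Let $G$ say that the block consists of an ordinary slab, a lock at $0$ with gains $(H,H)$, and an ordinary slab. Suppose that $G$ occurs at a candidate. By (i) and the range penalties, paths which meet the box have free energy at most $C_2=C_2(U,W)$ plus the gains of the windows they use. By (ii) the other paths have free energy at most $U$. For both sources, paths from $\pm U$ through the lock get at least $2H-C_2$, after enlarging $C_2$ in terms of $U'$. So these two points have deficits at most $y_0=2C_2$. This gives $e(-1)\le2y_0$ and, by (iii), $\Omega_{-1}(y_0)\ge\theta/8$.

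Take $H$ much larger than $y_0$. Then all paths with deficit at most $3y_0$ use both windows, so $\Omega_1(2y_0)=O(\log n)$ in unscaled units. Since $\Omega$ decreases, this cannot happen in two blocks which are disjoint in time. Also, the optimal path stays within bounded distance of the center of the block. So it happens at a bounded number of blocks, and \eqref{eq:harris} and Lemma \ref{lem:gate} finish the proof.
\end{proof}

A grid point $(z,t)$ of level $k$ is a \emph{contact} if two conditions hold, in the units of that level. First, some $(x,t)$ with $|x-z|\le1$ has both deficits at most $4$. Second, at time $t-1$, the function $D$ increases by at least $\theta$ (unscaled) between the $1$-ancestor of $z-2$ and the $2$-ancestor of $z+2$. This increase is the \emph{gap} of the contact.

\begin{lem}\label{lem:chain}
For any $\rho>0$, the constants $U,U',W$ can be chosen so that the following holds for $k_*/2\le k\le k_*$. Apart from a set of expected size $\epsilon_n$, every level $k$ contact has a \emph{depth} $j\ge0$ with these properties. The level $k-j$ block with the same center is a candidate. Inside its box an event of probability at most $\rho^j$ occurs. The level $k$ block is a candidate too, with constants depending on $j$, and with gap at least that of the contact.
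\end{lem}

\begin{proof}
Center at the contact. For $i\le k$ consider the two slabs $\pm[\tau_{i+1},\tau_i]$ at level $i$, with $\tau_{k+1}$ replaced by $0$. Let $X_i$ be the least power of two such that $\ce(R)$ holds in both for all dyadic $R\ge X_i$. If $X_i=2R$, then $\ce(2R)$ confines the paths, so the failure of $\ce(R)$ can be seen within distance $(2R)^C$. Thus $X_i=2R$ implies an event which depends only on that part of the two slabs and has probability at most $Ce^{-R^c}$.

Let $V_i\ge1$ be the least constant such that the level $i$ data are at most $V_i(1+|x|)$. Take the least $R\ge X_i$ with $\varrho(R)\ge V_i$, and carry the data across one of the slabs. By the first line of Proposition \ref{prop:apr}(b), for $|y|\le R$ the maximizer is within $CR$ and the new value is $O(R\varrho(R))$. For $|y|>R$ the new value is at most $C\varrho(R)|y|$. By the second line, the new data are at most $C\varrho(R)|y|+C\varrho(R)^{1/2}$ after normalization. Changing to the units of level $i+1$, we get
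\[V_{i+1}\le\frac CM\varrho(R)+CM\varrho(R)^{1/2}\le\frac{C'}MV_i+C_M\varrho(X_i).\]
Also $V_0\le\ell$ at a contact. For $g$ this was assumed above. For $f_i$ it follows from $f_i\le F_i-g$, since a nearly optimal path passes within distance $\ell$ one time unit earlier.

Call level $i$ \emph{good} if $X_{i'}\le\bar X2^{|i-i'|}$ for all $i'\le k$. Suppose that $i\ge k_*/4$ is good. For large $M$ the recursion bounds $V_{i-1}$ and $V_i$ by a constant, and $\ce$ at level $i-1$ then gives (i). At finer levels $i'$, the data and the ancestors move by $O(2^{C(i'-i)})$ in the units of level $i'$. These amounts are summable in the units of level $i$, which gives (ii) and (iii). So the level $i$ block is a candidate.

Let $k-j$ be the finest good level. Then level $k$ is good for the constant $2^j\bar X$, which gives the last assertion. The $j$ levels finer than $k-j$ are not good, and this can only be caused by indices $i'>k-j$. Hence
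\[\sum_{i'>k-j,\ X_{i'}>\bar X}\big(1+2\log_2(X_{i'}/\bar X)\big)\ge j .\]
The local events which witness this lie in disjoint slabs, and they lie in the box of level $k-j$ if $W$ is large. By the exponential Markov inequality the probability is at most $\rho^j$ for large $\bar X$. In the same way, the probability that no level $i\ge k_*/4$ is good is at most $\rho^{k_*/4}$. For small $\rho$ this beats the number $n^{C\epsilon}\le M^{C'k_*}$ of grid points.
\end{proof}

The level $k$ grid is covered by $M^{Cj}$ translates of the level $k-j$ grid, and we take $\rho=M^{-C}/2$. Then the expected number of contacts of depth $j$ is at most $2^{-j}$ times the bound of Lemma \ref{lem:count} for level $k-j$. In particular \emph{the expected number of contacts at each level is bounded}.

\subsection*{The polymers merge abruptly}

\begin{lem}\label{lem:abrupt}
Let $k_*/2\le k\le k_*-2K$ and $y=\delta_{k+K/2}$. With probability $1-\epsilon_n$ there is an interval $[t_-,t_+]$ of length $\epsilon_n\tau_k$ such that $e(t_-)\ge y$ and $\Omega_{t_+}(y)\le2\log^3n$.
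\end{lem}

\begin{proof}
Take $\theta=\log^3n$, $k_1=k+\eta K$ and $k_2=k+2\eta K$, with $\eta$ small. The function $e$ passes from $2y$ to $y$ in at most $n^{C\epsilon}$ steps of level $k_1$. By \eqref{eq:drop} there is a level $k_1$ contact at a time $t$ with $e(t-\tau_{k_1})\ge y$ and $e(t)\le2y$. We may assume that its depth is at most $\eta K$. Put $t_\pm=t\pm\tau_{k_1}$.

Work at level $k_2$. Starting from the point which attains $e(t)$, follow the optimal path $\gamma_0,\gamma_1,\dots$ for $m=\tau_{k_1}/(\ell\tau_{k_2})$ unit slabs. Both of its deficits stay below $3y$, and it stays well inside the box of the candidate given by Lemma \ref{lem:chain}. The differences $g(\gamma_l)-g(\gamma_{l+1})$ are at most $\ell$, and by \eqref{eq:tau} their sum is at least $-\ell\sqrt m$. So at least $m/\ell$ of them exceed $-c_0/4$. Call these slabs \emph{heavy}.

In a unit slab take an entrance cell and an exit cell of width $1/\ell$, and a rectangle of width $\ell$ around them. Let $\hat f_i$ and $\hat g$ be the maxima of the data on the cells. For source $i$, let $Y$ be the free energy of the paths which join the cells inside the rectangle, and $Y'$ that of the paths which avoid the rectangle. Condition on the weights outside the rectangle. By Proposition \ref{prop:apr}(c) and \eqref{eq:dens},
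\[\pp\big(Y\ge\hat f_i+\hat g-c_0/2,\ |Y-Y'|\le4y/\delta_{k_2}\big)\le Cy/\delta_{k_2}.\]
Being a candidate does not depend on the box. So we can sum this bound over the candidates and over the $\ell M^{C\eta K}$ choices inside each. For small $\eta$, no such tie occurs, except with probability $\epsilon_n$.

In a heavy slab the cells of $\gamma_l$ and $\gamma_{l+1}$ satisfy the first inequality, by the regularity of $g$ and the bound $f_i\le F_i-g$. Also $Y$ is within $3y$ of $F_i$, in unscaled units. Hence every path with deficit at most $2y$ meets the rectangle. Now suppose that $\Omega_{t_+}(y)>2\log^3n$. Then at the end of every heavy slab, $D$ varies by more than $\frac32\log^3n$ within distance $\ell$ of the path. This produces $m/\ell$ contacts on $\ell$ translates of a grid of scale $\ell\delta_{k_2}$. By Markov's inequality it has probability at most $\ell/m=\epsilon_n$.
\end{proof}

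By \eqref{eq:S}, the interval $[t_-,t_+]$ has $\sj$-measure $1-O(n^{-1/2})$. Thanks to the random shift, with probability $1-\epsilon_n$ it lies in a single level $k$ slab, at distance at least $\tau_{k_1}$ from its ends.

\subsection*{Contraction}
Mix two experiments with equal probabilities, and include the choice in every $\cf_I$. For a slab $I$ of one of the time grids put
\[A_I=\ee[\sa(I)\,|\,\cf_I],\qquad J_I=\ee[\sj(I)\,|\,\cf_I],\qquad a_I=A_I/J_I\in[0,1].\]
Under the measure $\pp(d\omega)\,\sj(dt)$, the values $a_I$ for the slabs containing $t$ form a martingale in the level. Let $\bar a$ be its mean, and let $v_k=\sum_I\ee[J_I(a_I-\bar a)^2]\le1$, where the sum is over level $k$.

\begin{lem}\label{lem:doeblin}
For $k_*/2\le k\le k_*-2K$ we have $v_{k+2K}\ge(1+c)v_k-\epsilon_n$.
\end{lem}

\begin{proof}
Let $I$ run over the level $k$ slabs. We ignore errors whose expectations add up, over all $I$, to $\epsilon_n$. So $J_I$ is the conditional probability that $[t_-,t_+]$ lies in $I$.

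We first find candidates with a macroscopic gap. Take $\theta=\log^4n$, and consider contacts of level $k+K$ in $I$, at distance at least $\tau_{k_1}$ from its ends. Depths above $K/4$ are negligible. For smaller depths, the event in Lemma \ref{lem:count} forces $t\in[t_-,t_+]$. So the conditional expected number of contacts of depth $j$ is at most $C2^{-j}J_I$. On the other hand, $e$ passes from $2\delta_{k+K}$ to $\delta_{k+K}$ during $[t_-,t_+]$. By \eqref{eq:drop}, the gaps $q$ of the contacts there satisfy $\sum\min(q,1)\ge\frac12$ at level $k+K$. Contacts with $q<\eta$ or depth above $j_0$ contribute at most $C(\eta+2^{-j_0})J_I$ to the conditional mean of this sum. Fix $\eta$ small and $j_0$ large. With new constants $U,U',W$, we conclude that
\begin{equation}\label{eq:many}
\ee\big[\#\{\text{level $k+K$ candidates in $I$ with gap at least }\eta\}\ \big|\ \cf_I\big]\ge J_I/4 .
\end{equation}

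In such a block let $G$ be the event that the following occur in order:
\begin{itemize}
\item a lock at $U+1$ with gains $(\gamma,H)$, and a lock at $-U-1$ with gains $(2H,H)$;
\item an ordinary slab, and a lock at $0$ with gains $(H,H)$;
\item an ordinary slab, and a last lock at $0$ with gains $(H,H)$.
\end{itemize}
The first gate is preceded by a plain slab, so that it ends at a fixed time. Here $H$ is large, and the precision is then chosen fine enough in terms of $H$ and $\eta$. The \emph{core} is the part of the box after the first gate.

No path can profit from windows at both $U+1$ and $-U-1$. So, as in Lemma \ref{lem:count}, every path with deficit at most $1$ uses one of the first two locks and both of the last two, and it stays in the box. Let $k_\pm$ be the largest free energy of such paths from the entrance of the neck at $\pm(U+1)$ to the end of the block. These numbers depend only on the core, and $|k_+-k_-|\le C$ with $C$ independent of $H$. Choose $\gamma\in[H,3H]$, as a function of the core and the data, so that
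\[f_1(U+1)+\gamma+k_+=f_1(-U-1)+2H+k_--\eta/2 .\]
The gap is at least $\eta$. Therefore source $1$ prefers the left lock and source $2$ the right lock, each by at least $\eta/4$. By \eqref{eq:harris} and Lemma \ref{lem:gate}, there is a law $\mathbb Q$ for the core, not depending on the data or the experiment, such that for $\phi\ge0$
\begin{equation}\label{eq:minor}
\ee[\phi(\text{core});G,\text{ candidate}\mid\text{data}]\ge c\,\mathbb Q[\phi]\;\pp(\text{candidate}\mid\text{data}).
\end{equation}

Let $I'$ run over the level $k+2K$ slabs between the second lock and the last one. At the start of this period $e\ge\eta/8$, and after the third lock $\Omega(1)$ is of logarithmic size. So $\sum\sj(I')=1-O(n^{-1/2})$ by \eqref{eq:S}. Consider the points in this period with $d_i\le\eta/8$. By the product form of the free energy across a lock, the core determines these points, and it determines $f_i$ and $g$ on them up to additive constants and unscaled errors $O(\log n)$.

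We claim that the core therefore determines $\sj(I')$, $A_{I'}$ and $J_{I'}$ up to $n^{-1+C\epsilon}$. By \eqref{eq:area}, each of them is $(2\kappa^2)^{-1}$ times the difference of the integrals $\int(F_2-b)\,dF_1$ over the sweeps at the two ends of $I'$. For $A_{I'}$ and $J_{I'}$ this is averaged over fresh weights in $I'$. The constant $b$ is arbitrary, and we choose it so that $|F_2-b|\le n$. Fresh weights in $I'$ and the shift by $r$ change deficits by $o(1)$ at level $k+K$. So only the points above affect the sweeps, and the sweeps are determined up to $O(\log n)$. They are monotone curves of diameter $O(\kappa)$, so integration by parts proves the claim.

Slabs with $J_{I'}<n^{-1/4}$ have negligible total $\sj$-measure, and there are at most $n^{C\epsilon}$ slabs. It follows that on $G$ the sum $\sum\sj(I')a_{I'}$ equals a function $\hat a$ of the core, up to a negligible error. As in Lemma \ref{lem:count}, $G$ occurs at a bounded number of candidates. By orthogonality of martingale increments, Jensen's inequality, \eqref{eq:minor} and \eqref{eq:many},
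\begin{align*}
v_{k+2K}-v_k&=\sum_I\sum_{I'\subset I}\ee\big[\sj(I')(a_{I'}-a_I)^2\big]\\
&\ge c\sum_I\ee\big[J_I\,\mathbb Q[(\hat a-a_I)^2]\big]-\epsilon_n
\ge c\sum_I\ee\big[J_I(\mathbb Q[\hat a]-a_I)^2\big]-\epsilon_n\ge cv_k-\epsilon_n.\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:mix}]
Lemma \ref{lem:doeblin} can be iterated about $k_*/(4K)\ge cK$ times. Since $v_k\le1$, we get $v_k=\epsilon_n$ for $k=\lceil k_*/2\rceil$. Resampling a slab of that level changes $\Psi$ by $\epsilon_n$. So in both experiments, up to errors $\epsilon_n$,
\[\ee[\Psi\,\sa]=\sum_I\ee[\Psi A_I]=\bar a\sum_I\ee[\Psi J_I]=\bar a\,\ee[\Psi\,\sj([0,2T))]=\bar a\,\ee\Psi .\]
Keeping one of the two experiments fixed shows that one value of $\bar a$ serves for all.
\end{proof}

\section{Brownian increments and curvature}\label{sec:brown}

We work at scale $\delta=n^{1+\epsilon}$, with a bounded slope $\la$ and $N\in[n^A,n^{2A}]$. Let $S=S^\la_N$. Take points $x_0<\dots<x_m$ in $r\zz$, with $m$ and the $|x_l|$ at most $e^{c'K}$ for a small $c'$. Let $\Delta_l=S(x_l)-S(x_{l-1})$.

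\begin{prop}\label{prop:stein}
There is $\sigma=\sigma(\la_0)>0$ such that, if $\Phi(\Delta)$ and its first two derivatives are bounded by $1$,
\[\ee[\Delta_l\Phi]=\sigma^2(x_l-x_{l-1})\,\ee[\p_l\Phi]+\epsilon_n .\]
\end{prop}

\begin{proof}
Write $\nabla S(x)=S(x+r)-S(x)$ and $\kappa'=\kappa-\la r$, so that $g'-g=\nabla S-\kappa'$ at time $0$. In the present units $\kappa=n^{-3\epsilon}\log^2n$ and $\kappa^2/r=\log^4n$.

Add a source $x\in r\zz\cap(x_{l-1},x_l)$ at distance at least $n^{-\epsilon}$ from the ends. Apply \eqref{eq:area} on $[0,N)$ with $dF_i$ belonging to $x$. The integral over $\Gamma_0$ is $\tilde\Phi\,(\nabla S(x)-\kappa')$, where $\tilde\Phi$ is the value of $\Phi$ after the sources $x_l,\dots,x_m$ have moved. By Lemma \ref{lem:abrupt}, the increments change negligibly along $\Gamma_N$, so that integral is $-\kappa'\Phi$. On the right we may replace $F^p$ by $F$, since they differ by at most $2\kappa$, and then use Proposition \ref{prop:mix}. The derivatives of $\Phi$ in the values at the sources to the right of $x$ add up to $\p_l\Phi$, and those to the left add up to $-\p_l\Phi$. Therefore
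\[\ee\big[\tilde\Phi\,(\nabla S(x)-\kappa')\big]+\kappa'\ee\Phi=4\bar a\kappa^2\,\ee[\p_l\Phi]+\epsilon_n\kappa^2 .\]

Next apply \eqref{eq:area} to a first derivative of $\Phi$, with $dF_i$ belonging to $x_j$, and use only $\sa\le1$. This gives $\ee[\p\Phi\,\nabla S(x_j)]=O(m^C\kappa^2)$. By Taylor's formula $\ee[\tilde\Phi-\Phi]=-\kappa'\ee[\p_l\Phi]+\epsilon_n\kappa$. Hence
\[\ee[\tilde\Phi\,\nabla S(x)]=r\sigma_n^2\,\ee[\p_l\Phi]+r\epsilon_n,\qquad\sigma_n^2=(4\bar a-1)\kappa^2/r .\]
Now sum over $x$, noting that $\tilde\Phi$ does not depend on $x$. The omitted points are controlled by \eqref{eq:incr}, and $\tilde\Phi-\Phi=O(m\kappa)$. This proves the formula with $\sigma_n$ in place of $\sigma$.

A truncated linear $\Phi$ gives $\Var S(x)=\sigma_n^2x+\epsilon_n$ for $x$ of order one. We can use the same unscaled point and horizon for $n$ and for $n'\in[n,2n]$, so $\sigma^2_{n'}-\sigma^2_n=\epsilon_n$. This is summable over dyadic $n$. The limit is positive by Lemma \ref{lem:meet}.
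\end{proof}

Let $B$ be a standard two-sided Brownian motion, and let $\Delta'$ be the increments of $\sigma B$. Differentiate $\ee\phi(\sqrt u\,\Delta+\sqrt{1-u}\,\Delta')$ in $u$ and use the proposition. This gives
\begin{equation}\label{eq:clt}
|\ee\phi(\Delta)-\ee\phi(\Delta')|\le\epsilon_n\|\phi\|_{C^3}.
\end{equation}
Together with \eqref{eq:incr}, it shows that $S$ converges to $\sigma B$.

\begin{prop}\label{prop:curv}
The function $\Lambda$ is $C^2$, and $\Lambda''>0$.
\end{prop}

\begin{proof}
The quantity $\ee h^\la_{N+\tau(\delta)}-\ee h^\la_N$ equals $\ee\max_y(L(0,0;y,1)+\la y+S(y))$, with $S$ independent of $L$. By Lemma \ref{lem:fluct}, its average over the allowed horizons is $\Lambda(\la)$, in scaled units and up to a negligible error. For $|\la|\le1$, Proposition \ref{prop:apr} lets us restrict to $|y|\le R$, where $R$ is a power of $\log n$. Replace $S$ by its values on a grid of mesh $e^{-c''K}$, smooth the maximum at the same precision, and use \eqref{eq:clt}. For small $c''$ this gives
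\[\Lambda(\la)=\mathsf G(\la)+\epsilon_n,\qquad\mathsf G(\la)=\ee\max_{|y|\le R}\big(L(0,0;y,1)+\la y+\sigma B(y)\big).\]

By the Cameron-Martin formula $|\mathsf G'''|\le\ell$. By the same formula $\sigma\mathsf G''(0)=\Cov(X,B(R)-B(-R))$, where $X$ is the maximizer. Decompose $B$ into bridges and increments on $[-R,-2]$, $[-2,2]$ and $[2,R]$. Then $X$ increases with each of the three increments. With probability at least $\frac12$, a large fixed middle increment forces $X\ge1$ and its negative forces $X\le-1$. Hence $\mathsf G''(0)\ge c$.

So on the interval $|\la|\le\epsilon_n^{1/3}$, the function $\Lambda$ is a quadratic polynomial with leading coefficient at least $c$, up to an error $\ell\epsilon_n$. Return to the original units, and let $\mathsf D(\la,\mu)=\mu^{-2}(\Lambda(\la+\mu)+\Lambda(\la-\mu)-2\Lambda(\la))$. We have shown that, locally uniformly in $\la_0$,
\[\frac{\mathsf D(\la,\mu')}{\mathsf D(\la_0,\mu)}=1+O\big(e^{-c\sqrt{\log(1/\mu)}}\big)\qquad\text{for }|\la-\la_0|\le\mu,\quad\mu/2\le\mu'\le\mu .\]
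The errors are summable over dyadic $\mu$. So $\mathsf D(\cdot,\mu)$ converges locally uniformly to a positive continuous function.
\end{proof}

\section{Identification of the limit}\label{sec:ident}

We now have $\tau(\delta)\asymp\delta^3$, and we use the normalization of Theorem \ref{thm:dl}. Proposition \ref{prop:apr}(b) bounds all moments of spatial increments. Adding a slab of duration $\ep$ moves the endpoint by $O(\ep^{2/3})$ and contributes $O(\ep^{1/3})$, with all moments and up to logarithms, so time increments are controlled as well. By Kolmogorov's criterion the rescaled free energies are tight.

Let $\cl$ be a subsequential limit. It is continuous and stationary, it has independent increments, and $\cl(x,s;y,t)=\max_z(\cl(x,s;z,u)+\cl(z,u;y,t))$. It satisfies Proposition \ref{prop:apr}(a) at every scale. The lower tail of $\cl(0,0;0,\ep)$ is exponential at scale $\ep^{1/3}$ by log-concavity, so $\cl(0,0;0,t)$ has all exponential moments. Because paths are confined, distant regions are asymptotically independent.

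From now on Brownian motions have diffusion coefficient $2$. Put $Tg(x)=\max_y(\cl(x,0;y,t)+g(y))$. Let $g$ be a two-sided Brownian motion with drift $\mu$. Section \ref{sec:brown}, applied at two horizons, gives
\begin{equation}\label{eq:inv}
Tg-Tg(0)\overset d=g-g(0),\qquad\ee[Tg(0)-g(0)]=t\mu^2/4 .
\end{equation}

Let $\nu_{a,b}$ be the measure on paths $B$ whose restriction to $[-R,R]$ has density $e^{aB(-R)+bB(R)-(a^2+b^2)R}$ with respect to Brownian motion with Lebesgue starting height. Under it, $B(0)$ has density $e^{(a+b)y}$, and $B$ has drifts $2a$ to the left and $2b$ to the right. For upper semicontinuous $h$ and $a+b>0$, define
\[K^h(a,b)=\nu_{a,b}\big(B(x)\le h(x)\text{ for some }x\big)=\frac1{a+b}\,\ee\big[e^{(a+b)\max(h-B)}\,\big|\,B(0)=0\big].\]
Let $h_0$ be continuous on a compact interval and equal to $-\infty$ outside it, and put $h_t(y)=\max_x(h_0(x)+\cl(x,0;y,t))$.

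\begin{lem}\label{lem:eigen}
The process $m_t(a,b)=e^{-t(a^3+b^3)/3}K^{h_t}(a,b)$ is a martingale.
\end{lem}

\begin{proof}
Put $g=-B$. By \eqref{eq:inv}, $T$ preserves $\nu_{0,0}$. So for large $R$,
\[K^{h_0}(a,b)=\int\nu^R_{a,b}(dg)\ \ee\Big[\mathbf 1_{\max(h_0+Tg)\ge0}\ e^{-a(Tg-g)(-R)}\,e^{-b(Tg-g)(R)}\Big],\]
where $\nu^R_{a,b}$ agrees with $\nu_{a,b}$ on $[-R,R]$ and has no drift outside. Integrate out the height and let $R\to\infty$. The three factors become independent, and all their moments are bounded. Since $\max(h_0+Tg)=\max(h_t+g)$, we get
\[\ee K^{h_t}(a,b)=e^{\psi_-(a)+\psi_+(b)}K^{h_0}(a,b),\]
with continuous functions $\psi_\pm$ which vanish at $0$ and do not depend on $h_0$.

Take $h_0$ supported at $0$ and $a=\theta-b$. The identity becomes $\log\ee e^{\theta Tg(0)}=\psi_-(\theta-b)+\psi_+(b)$, where $g(0)=0$. Let $\theta\downarrow0$. First we get $\psi_-(-b)=-\psi_+(b)$, and then, by \eqref{eq:inv}, $\psi_+$ has left derivative $tb^2$. So $\psi_\pm(b)=tb^3/3$. The identity extends to the initial data $h_s$ by monotone convergence.
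\end{proof}

\begin{lem}\label{lem:minor}
For $a,a',b,b'>0$, the process $m_t(a,b)m_t(a',b')-m_t(a,b')m_t(a',b)$ is a martingale.
\end{lem}

\begin{proof}
Condition on $h=h_s$ with $s>0$, and write $K_{ab}=K^\zeta(a,b)$, where $\zeta=h_{s+\ep}$. By Lemma \ref{lem:eigen} it is enough to show that
\begin{equation}\label{eq:cov}
\Cov(K_{ab},K_{a'b'})-\Cov(K_{ab'},K_{a'b})=o(\ep)\quad\text{in }L^1 .
\end{equation}
Put $w=\ep^{0.66}$ and $d=\ep^{0.26}$. With errors $O(\ep^2)$ we may make the following reductions. We restrict $\zeta$ to $|x|\le R=c\log(1/\ep)$. We assume that $h$ varies by at most $d$ over distances up to $3w$ there. We allow only paths of range at most $w$, and we clip $\zeta$ to $[h-d,h+d]$. Finally we replace $\cl$ by the lattice model, with $n$ large in terms of $\ep$. Then $\zeta$ is a function of independent strips of width $w$, and strip $j$ affects it only on a window of length $3w$.

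Let $\zeta^j$ be obtained by resampling strip $j$. Let $\tilde\zeta$ and $\tilde\zeta^j$ be obtained from $\zeta$ and $\zeta^j$ by one common resampling of the strips to the right of $j$. The martingale decomposition gives
\[\Cov(K_{ab},K_{a'b'})=\tfrac12\sum_j\ee\big[(K^\zeta-K^{\zeta^j})(a,b)\,(K^{\tilde\zeta}-K^{\tilde\zeta^j})(a',b')\big].\]
The first factor is $\iint u_a(y)\Theta_j(y,y')v_b(y')\,dy\,dy'$. Here $u_a$ and $v_b$ are the weights of paths which stay above $\zeta$ to the left and to the right of the window, and $\Theta_j$ is the difference of the two killed heat kernels across the window. The second factor has the same form, with $\tilde\Theta_j$ and $\tilde v$ but with the \emph{same} $u$. Since $d^2/w$ is a negative power of $\ep$, only heights within $Cd$ of $h$ matter.

Up to a constant, $v_{b'}/v_b$ is the mean of $e^{(b'-b)B(R)}$ for a Brownian motion with drift conditioned to stay above the barrier. It is monotone in the starting height and in the barrier \cite[Lemmas 2.6 and 2.7]{CH}. Raising both by $Cd$ multiplies it by $e^{C(b'-b)d}$. So on the relevant heights $v_{b'}/v_b$ and $\tilde v_{b'}/\tilde v_b$ agree up to a factor $1+O(d)$, and $u_{a'}/u_a$ is constant up to such a factor.

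Average the formula above over the two orders of the arguments of each covariance. The $j$th term of \eqref{eq:cov} then has the integrand
\[\frac14\,u_a\Theta_jv_b\cdot u_a\tilde\Theta_j\tilde v_b\cdot\Big(\frac{u_{a'}}{u_a}(y)-\frac{u_{a'}}{u_a}(\tilde y)\Big)\Big(\frac{v_{b'}}{v_b}(y')-\frac{\tilde v_{b'}}{\tilde v_b}(\tilde y')\Big).\]
So it is at most $Cd^2\,\ee[N_j\tilde N_j]$, where $N_j$ is the $\nu_{a,b}$-measure of the paths which stay above exactly one of $\zeta$ and $\zeta^j$, and $\tilde N_j$ is its analogue for $\nu_{a',b'}$, $\tilde\zeta$ and $\tilde\zeta^j$.

All these paths stay above $h-d$ and hit $h+d$. Hence $\tilde N_j\le CdK^h(a',b')$. By symmetry, $\ee N_j$ is twice the mean measure of the paths which stay above $\zeta^j$ and hit $\zeta$. Such a path hits $\zeta$ only in the $j$th window, so it is counted for a bounded number of $j$. Hence $\sum_j\ee N_j\le CdK^h(a,b)$. The total is $O(d^4)=O(\ep^{1.04})$.
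\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dl}]
Let $g$ be finite on a finite set and $-\infty$ elsewhere. Let $\mathsf P_T(h)$ be the probability that the KPZ fixed point started from $h$ lies below $-g$ at time $T$. By \cite[Section 4]{MQR}, which extends the continuum statistics formula of \cite{CQR}, $\mathsf P_T(h)$ is the Fredholm determinant of the product of the Brownian hitting operators of $h$ and $-g$, with one of them conjugated by $e^{T\p^3/3}$. Write the Airy functions as integrals over the upward contour $\{1+ue^{\pm i\pi/4}:u\ge0\}$ and expand the determinant. For compactly supported $h$ the formula reads
\begin{equation}\label{eq:fred}
\mathsf P_T(h)=\sum_{k\ge0}\frac{(-1)^k}{k!}\int\prod_{i=1}^k\frac{da_i\,db_i}{(2\pi\mathrm i)^2}\,e^{T(a_i^3+b_i^3)/3}K^g(b_i,a_i)\ \det\big[K^h(a_i,b_j)\big]_{i,j=1}^k .
\end{equation}

By Proposition \ref{prop:apr}(a) and the Borel-Cantelli lemma, almost surely $h_s(x)\le H-cx^2/t$ for all $s\le t$ and some finite $H$. Let $h$ satisfy such a bound. Decompose $K^h$ according to the outermost unit interval in which $B$ hits $h$. On the contour this gives, with $u=|a|+|b|$,
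\[|K^h(a,b)|\le C\sum_{R\ge0}e^{Cu^2(R+1)+Hu-cuR^2/t}\le e^{Ctu^3+C_{H,t}u^2}.\]
Also $|K^g|\le e^{C_gu^2}$. So if $T\ge C't$, Hadamard's inequality shows that \eqref{eq:fred} converges uniformly over such $h$, and the formula extends to them.

Stop when $\max_x(h_s(x)+cx^2/t)$ reaches a large level. The stopped processes $m_s(a,b)$ are bounded and continuous. By analyticity, Lemmas \ref{lem:eigen} and \ref{lem:minor} hold for them with complex parameters. The second lemma says that
\[[m(a,b),m(a',b')]=[m(a,b'),m(a',b)].\]
So the second order terms in It\^o's formula for $\det[m_s(a_i,b_j)]$ cancel in pairs, and every such determinant is a martingale. By \eqref{eq:fred}, $\mathsf P_{T+t-s}(h_s)$ is a local martingale. It is bounded, and therefore
\[\ee\,\mathsf P_T(h_t)=\mathsf P_{T+t}(h_0)\qquad\text{for }t\le T/C'.\]
The constant $C'$ does not depend on $h_0$, and the identity extends to the initial data $h_s$ by monotone convergence. So we can iterate it to cover all $t,T>0$. Letting $T\to0$ shows that $h_t$ has the law of the KPZ fixed point.

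Dauvergne and Zhang \cite{DZ} proved that the directed landscape is the only random function which has independent increments, satisfies the triangle inequality and has KPZ fixed point marginals. Hence $\cl$ is the directed landscape. The statement about $\Lambda$ is Proposition \ref{prop:curv}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:end}]
We return to the original coordinates. The function $\Lambda$ is increasing and nonnegative, and $\Lambda\ge\ee h_1^\la\to\infty$ as $\la\uparrow-\ee\omega$. So there is a slope $\la$ with $\Lambda'(\la)=1$. By Theorem \ref{thm:dl}, the limiting point-to-point free energy is $\inf_\mu(t\Lambda(\mu)-\mu x)$. It is symmetric in $x$ and $t$, and its gradient at $(1,1)$ is $(-\la,\Lambda(\la))$. Hence $\Lambda(\la)=-\la$.

A walk of length $n$ corresponds to an up-right path ending at $(x,t)$, with $x+t=n$ and $x-t=\pi(n)$. At these points the centering in Theorem \ref{thm:dl} is $n\Lambda(\la)+O(1)$. Put $c_2=2^{-1/3}\chi$ and $c_3=2^{2/3}/\xi$. As a function of $y=c_3n^{-2/3}\pi(n)$, the centered point-to-point free energy divided by $c_2n^{1/3}$ converges locally uniformly to $\cl(0,0;y,1)=\aip(y)-y^2$. By Proposition \ref{prop:apr}(a), it is bounded for all $y$ by a tight random variable minus $c|y|$. There are only $n+1$ endpoints, and the limit has a unique maximizer. So the polymer measure concentrates at the maximizer, and the rescaled $\log Z_n$ converges, jointly with it, to the maximum.
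\end{proof}

\appendix

\section{Technical estimates}\label{sec:tech}

Here we prove Proposition \ref{prop:apr}, using only Section \ref{sec:incr}. We use the original units unless a scale is specified. For a closed interval $J$ of slopes put
\[s=s(n,J)=|J|^{-1}+\log n+\sqrt{n\nu(J)} .\]
Given $\la$ and $v\in\p\Lambda(\la)$, center $L$ and the positions as in Section \ref{sec:scale}. Let $\mathcal R$ be the least $R$ such that the paths staying in $[-R,R]$ carry half of the weight in $h^\la_n$. Put
\[\Xi_\eta=\max_{0\le t<t'\le n,\ x,y}\big(L(x,t;y,t')+2\eta|y-x|-\eta|x|\big)_+ .\]

\begin{lem}\label{lem:fluct}
For $\la$ in the middle half of $J$ and $k\le n$,
\[\|h^\la_k-k\Lambda(\la)\|_\psi\le Cs,\qquad\|\mathcal R\|_\psi\le Cs^2,\qquad\|\Xi_{|J|/100}\|_\psi\le C|J|s^2 .\]
\end{lem}

\begin{proof}
Let $\Sigma(J')<\infty$ be the supremum of the first norm over slopes in $J'\subset J$ and $k\le n$. Suppose that $[\la-3\eta,\la+3\eta]\subset J'$, and put $H=\Sigma(J')+\eta n\nu(J)+\eta^{-1}+\log n$. After centering at $\la$, we have $\|h_k^\mu\|_\psi\le CH$ for $|\mu|\le3\eta$.

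We first show that $\|\Xi_\eta\|_\psi\le CH$, by two stopping arguments. Let $g_t(x)=h_n^{2\eta}(x,t)-2\eta x$. Stop at the largest $t$ at which $g_t(x)-\eta|x|/2>u$ for some $x$. Then
\[\log\sum_{x'}e^{g_0(x')-\eta|x'|/2}\ge u+\log\sum_{x'}e^{L(x',0;x,t)+2\eta(x-x')-\eta|x-x'|/2}.\]
The last term uses only unexplored weights. By rotating the lattice and using Jensen's inequality, it is bounded below in law by $2h^{2\eta}_t-h_t^{3\eta}\oplus h_t^\eta$. So it exceeds $-CH$ with conditional probability at least $\frac12$. The left side has norm at most $CH$ by \eqref{eq:incr}. Hence the positive part of $\max_{t,x}(g_t(x)-\eta|x|/2)$ has norm at most $CH$. The same bound follows for the positive part of
\[W_{t'}=\log\sum_{t<t',\,x,y}e^{L(x,t;y,t')+2\eta(y-x)-\eta|x|}\]
at $t'=n$. By Jensen's inequality, $W_n-W_{t'}$ is at least an average of the $g_{t'}(y)$, with weights determined by the rows before $t'$. Stopping at the first $t'$ with $W_{t'}>u$ therefore bounds $\max_{t'}W_{t'}$. The slope $-2\eta$ is treated in the same way.

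Paths which leave $[-R,R]$ have free energy at most $2\Xi_\eta-\eta R+C\log(n/\eta)$. So $\|\mathcal R\|_\psi\le R_0:=CH/\eta$. The free energies from $0$ and from $3R$, each restricted to a strip of half-width $R$, are independent. Comparing them through \eqref{eq:incr}, we get for $R\ge CR_0$ that
\[\pp\big(|h^\la_n-\operatorname{median}|>u\big)\le C\big(e^{-cu}+e^{-cu^2/R}+e^{-R/R_0}\big).\]
The choice $R=u\sqrt{R_0}$ gives $\|h^\la_n-\ee h^\la_n\|_\psi\le C\sqrt{R_0}$.

For the mean put $\eta'=R_0^{-1/2}\le\eta$. Let $\langle\cdot\rangle$ denote the polymer average and $X$ the centered endpoint. By \eqref{eq:incr}, for every $N$,
\[\ee h^\la_{n+N}-\ee h^\la_N-\ee h_n^\la\le\frac C{\eta'}+\ee\log\langle e^{\eta'|X|}\rangle\le\frac C{\eta'}+\frac{\eta'}\eta\,\ee\log\langle e^{\eta|X|}\rangle\le C\sqrt{R_0}.\]
Averaging over $N$ gives $0\le n\Lambda(\la)-\ee h_n^\la\le C\sqrt{R_0}$. The same argument applies to each $k\le n$.

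Let $J_j$ be the interval concentric with $J$ of length $(1-2^{-j-2})|J|$, and take $\eta=c2^{-j}|J|$. We have shown that $\Sigma(J_j)\le C\sqrt{H/\eta}\le\frac14\Sigma(J_{j+1})+C2^js$. Iterating gives $\Sigma(J_0)\le Cs$, and the other two bounds follow.
\end{proof}

We will need the following consequence. Suppose that $[\la-\mu,\la+\mu]$ lies in the middle half of $J$ and that $\mu\ge c|J|$. Consider the polymer from $0$ with slope $\la$ and any horizon $N\ge n$, and let $X_n$ be its position at time $n$. With probability $1-Ce^{-u}$,
\begin{equation}\label{eq:exit}
n\Lambda'(\la-\mu)-Cus/\mu\le X_n\le n\Lambda'(\la+\mu)+Cus/\mu
\end{equation}
holds with quenched probability at least $1-e^{-us}$, for any choice of subgradients. Indeed, by \eqref{eq:incr} the data at time $n$ differ from linear data by at most $Cus+c|y-nv|/s$. The paths which violate \eqref{eq:exit} are bounded using $h_n^{\la\pm\mu}$, and the total is bounded below using $h^\la_n$ and $\mathcal R$.

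\begin{lem}\label{lem:strict}
For all short intervals $J$ we have $\nu(J)\ge|J|^8$.
\end{lem}

\begin{proof}
Suppose not. Put $\mu=|J|$ and $n=\mu^{-6}$, so that $s\le C/\mu$, and let $\la$ be the center of $J$. With annealed probability at least $c$, the polymer stays in a strip with $Cn\mu^{-2}$ sites and has total weight at most $Cn$. It then visits at least $n/2$ sites of the strip at which $\omega\le C$. The derivative of $h^\la_n$ in $\omega(p)$ is the probability of visiting $p$, and it changes by a bounded factor as $\omega(p)$ ranges over a bounded set. So the covariances $\Cov(h_n^\la,\omega(p))$ add up to at least $cn$ over the strip. Bessel's inequality gives $\Var h^\la_n\ge cn\mu^2=c\mu^{-4}$, which contradicts Lemma \ref{lem:fluct}.
\end{proof}

\begin{lem}\label{lem:meet}
Let $J=[\la-8\mu,\la+8\mu]$ and $x\geq1$. Suppose that the intervals $(\la+\mu,\la+2\mu)$ and $(\la-2\mu,\la-\mu)$ both have $\nu$-measure at least $(4x+s\mu^{-1}\log^3n)/n$. Then there are an interval $Y$ and a variable $\zeta\ge0$ with mean $6\mu x$ such that the following holds outside an event of superpolynomially small probability. The polymers from $0$ and $x$, with slope $\la$ and horizon $N\ge n$, lie in $Y$ at time $n$ with quenched probability $1-O(1/n)$, and $Q([0,x]\times Y)\le\zeta+O(1/n)$.

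In particular $\Var S^\la_N(x)\ge cx$ for $N\ge Cx^C$.
\end{lem}

\begin{proof}
Use \eqref{eq:exit} with $u=\log^2n$ and the slopes $\la$ and $\la\pm3\mu$. We can choose $Y$ so that the polymers with slopes $\la\pm3\mu$ end on opposite sides of it. Then \eqref{eq:comp} gives the bound, with $\zeta$ the increment of $h_n^{\la+3\mu}-h_n^{\la-3\mu}$ over $[0,x]$.

Now take $\mu=c/x$. Lemma \ref{lem:strict} gives the hypothesis for $n=Cx^C$. So polymers starting at distance at most $x$ meet with probability at least $\frac12$, and Lemma \ref{lem:low} applies.
\end{proof}

\begin{lem}\label{lem:nondeg}
There is a constant $K_0$ with the following property. Let $|J|=\mu$ be small, let $n\ge K_0\mu^{-2}/\nu(J)$ with $\log n\le1/\mu$, and let $\la$ be within $3\mu$ of $J$. Then $\ee|h^\la_n-\ee h^\la_n|\ge c/\mu$.
\end{lem}

\begin{proof}
Write $9J$ for the concentric dilate. If $\nu(9J)>72\nu(J)$, replace $J$ by a subinterval of $9J$ with half the length and at least four times the mass, and repeat. This stops at an interval $J'$ within $C\mu$ of $J$, with $\nu(9J')\le72\nu(J')$ and $n|J'|^2\nu(J')\ge K_0$. Let $\la^-<\la^+$ be the two points at distance $|J'|$ from $J'$. Put $x=\eta\mu^{-2}$, with $\eta$ small.

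Apply \eqref{eq:exit} on $9J'$. With probability tending to one as $K_0\to\infty$, a deterministic point separates the polymers of slope $\la^-$ from those of slope $\la^+$ at time $n$, for both starting points $0$ and $x$. By \eqref{eq:comp}, we then have $S^{\la^-}_n(x)\le S^{\la^+}_N(x)+C\mu x+C$, for any given large $N$. Both variables are centered, and they have norm $O(\sqrt x)$. So their $L^1$ distance is at most $C\mu x+C+o(\sqrt x)$ as $K_0\to\infty$. By monotonicity in the slope, $S_n^\la(x)$ is within $C\mu x$ of $S_n^{\la^-}(x)$ in $L^1$.

By Lemma \ref{lem:meet} and \eqref{eq:incr}, $\ee|S^{\la^+}_N(x)|\ge c\sqrt x$. For small $\eta$ and large $K_0$ we conclude that $\ee|S^\la_n(x)|\ge c\sqrt x$, which implies the claim.
\end{proof}

\begin{lem}\label{lem:doub}
Adjacent short intervals of equal length have comparable $\nu$-measure.
\end{lem}

\begin{proof}
Let $J$ and $J_1$ be adjacent with length $\mu$, and suppose that $\nu(J_1)\le\nu(J)/H$ for a large fixed $H$. Center at the midpoint of $J_1$. Use the units $1/\mu$, $\mu^{-2}$ and $n=K_0\mu^{-2}/\nu(J)$ for free energy, space and time. By Lemma \ref{lem:strict}, logarithmic errors are negligible as $\mu\to0$. The bounds of Lemma \ref{lem:fluct} hold up to time $H$, with constants independent of $H$. So $Y=h^0_H$ has bounded variance. We will show that $\Var Y\ge cH$, which is a contradiction for large $H$.

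We have $\ee h_1^0\le0$. Together with Lemmas \ref{lem:fluct} and \ref{lem:nondeg} and with \eqref{eq:incr}, this gives a $c_0>0$ such that
\begin{equation}\label{eq:neg}
\pp\Big(\max_{|x|\le c_0}h^0_1(x,0)\le-c_0\Big)\ge c_0 .
\end{equation}
Let $g_i=h^0_H(\cdot,i)$, and let $\gamma_i$ be the optimal positions at integer times. The $\gamma_i$ and the differences $g_i(\gamma_i)-g_{i+1}(\gamma_{i+1})$ are bounded in $L^2$, and the differences add up to $Y$. So for at least $cH$ indices $i$, the difference exceeds $-c_0/4$ with probability at least $c$. Fix such an $i$, and condition on the weights outside the slab $[i,i+1]$.

Divide a large interval into small cells. Let $Y_{zz'}$ be the free energy of the paths which cross the slab from cell $z$ to cell $z'$. Let $\hat f(z)$ and $\hat g(z')$ be the maxima of $L(0,0;\cdot,i)$ and $g_{i+1}$ on these cells. By \eqref{eq:neg} and \eqref{eq:dens}, $Y_{zz'}$ has bounded conditional density above $\hat f(z)+\hat g(z')-c_0/2$. By the choice of $i$ and the regularity of $g_i$ and $g_{i+1}$, with probability at least $c/2$ the variable $Y$ equals, up to $o(1)$, one of the $Y_{zz'}$ lying in that range. Since the number of cells is bounded, the mean conditional variance of $Y$ is at least some $c_1>0$.

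Now take finer cells on a larger interval, and put $\tilde Y=\max_z(\hat f(z)+g_i(z))\vee(-C)$. We can arrange that $\|Y-\tilde Y\|_2$ is so small that the mean conditional covariance of $Y$ and $\tilde Y$ is at least $c_1/2$. Let $\zeta_i=\sum_zg_i(z)$. Both $Y$ and $\zeta_i-\tilde Y$ increase with the weights in the slab. By Harris' inequality, the same lower bound holds with $\zeta_i$ in place of $\tilde Y$. The variables $\zeta_i-\ee[\zeta_i\,|\,\text{rows after }i+1]$ are orthogonal and bounded in $L^2$. Bessel's inequality now gives $\Var Y\ge cH$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:apr}]
(a) The bound on $\Xi$ is Lemma \ref{lem:fluct} with $|J|=100/\delta$, combined with doubling. Let $M_j$ be the largest value of $L$ from the unit cell at $0$ to the unit cell at $j$, over all times up to $1$. Then $\sum_j\ee e^{c(M_j+|j|)}\le C$. Use this at scale $\delta/V$, and multiply over the $\tau(\delta)/\tau(\delta/V)$ independent slabs.

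(b) For slopes up to $C\varrho(r)$, Lemma \ref{lem:fluct} bounds the fluctuations by $C\sqrt r$ at scale $\delta$. The upper bound follows from $L(x,y)\le h^\la(x)-\la y$, with dyadic $\la$ close to $\pm c\varrho(|y-x|)$. By \eqref{eq:exit}, polymers from $[-r,r]$ with slopes $\pm C\varrho(r)$ end beyond $\pm r$. Then \eqref{eq:comp} and \eqref{eq:incr} bound the increments in $x$, and rotating the lattice bounds those in $y$. The value $h^0$ is attained at some $|y|\le r$, so the lower bound follows from the bound on increments. Confinement then follows from (a).

(c) The first bound is proved like \eqref{eq:neg}. For the second, let $M_j$ now be the largest value of $L$ over unit time between cells $0$ and $j$ of width $c_0$. For each $\theta>0$ we have
\[\ee e^{\theta h^0_k}\le\Big((1+o(1))\sum_j\ee e^{\theta M_j}\Big)^k,\]
while $\ee h^0_k/k\to0$. So the sum is at least $1-o(1)$. Suppose that along a sequence of scales the $M_j$ have limits which are all nonpositive. By (a) we may pass to the limit in the sum, and letting $\theta\to\infty$ shows that one of the limits has an atom at $0$. This contradicts the first bound and \eqref{eq:dens}. So $\pp(M_j\ge c)\ge c$ for some bounded $j$. The H\"older bound in (b) and translation invariance now give $d_0$.
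\end{proof}

\begin{thebibliography}{MFQR13}
\bibitem[AKQ14]{AKQ} T. Alberts, K. Khanin and J. Quastel. The intermediate disorder regime for directed polymers in dimension $1+1$. \emph{Ann. Probab.} 42 (2014).
\bibitem[ACQ11]{ACQ} G. Amir, I. Corwin and J. Quastel. Probability distribution of the free energy of the continuum directed random polymer in $1+1$ dimensions. \emph{Comm. Pure Appl. Math.} 64 (2011).
\bibitem[BCS06]{BCS} M. Bal\'azs, E. Cator and T. Sepp\"al\"ainen. Cube root fluctuations for the corner growth model associated to the exclusion process. \emph{Electron. J. Probab.} 11 (2006).
\bibitem[BHS22]{BHS} R. Basu, C. Hoffman and A. Sly. Nonexistence of bigeodesics in planar exponential last passage percolation. \emph{Comm. Math. Phys.} 389 (2022).
\bibitem[BK85]{BK} J. van den Berg and H. Kesten. Inequalities with applications to percolation and reliability. \emph{J. Appl. Probab.} 22 (1985).
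\bibitem[CH14]{CH} I. Corwin and A. Hammond. Brownian Gibbs property for Airy line ensembles. \emph{Invent. Math.} 195 (2014).
\bibitem[CQR13]{CQR} I. Corwin, J. Quastel and D. Remenik. Continuum statistics of the Airy$_2$ process. \emph{Comm. Math. Phys.} 317 (2013).
\bibitem[DaZ22]{DZhu} S. Das and W. Zhu. Localization of the continuum directed random polymer. arXiv:2203.03607.
\bibitem[DOV22]{DOV} D. Dauvergne, J. Ortmann and B. Vir\'ag. The directed landscape. \emph{Acta Math.} 229 (2022).
\bibitem[DZ24]{DZ} D. Dauvergne and L. Zhang. Characterization of the directed landscape from the KPZ fixed point. arXiv:2412.13032.
\bibitem[EJS20]{EJS} E. Emrah, C. Janjigian and T. Sepp\"al\"ainen. Right-tail moderate deviations in the exponential last-passage percolation. Preprint, 2020.
\bibitem[GPS13]{GPS} C. Garban, G. Pete and O. Schramm. Pivotal, cluster, and interface measures for critical planar percolation. \emph{J. Amer. Math. Soc.} 26 (2013).
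\bibitem[JRS26]{JRS} C. Janjigian, F. Rassoul-Agha and T. Sepp\"al\"ainen. Differentiability of the shape function in the planar corner growth model. arXiv:2611.33433.
\bibitem[Joh03]{J} K. Johansson. Discrete polynuclear growth and determinantal processes. \emph{Comm. Math. Phys.} 242 (2003).
\bibitem[Kes86]{K} H. Kesten. The incipient infinite cluster in two-dimensional percolation. \emph{Probab. Theory Related Fields} 73 (1986).
\bibitem[KSZ26]{KSZ} B. Ko{\l}odziejek, E. Sorensen and X. Zeng. KPZ and Edwards-Wilkinson scale fluctuation bounds for a generalized class of lattice growth models. arXiv:2612.24334.
\bibitem[KQ16]{KQ} A. Krishnan and J. Quastel. Tracy-Widom fluctuations for perturbations of the log-gamma polymer in intermediate disorder. arXiv:1610.06975.
\bibitem[KMH92]{KMH} J. Krug, P. Meakin and T. Halpin-Healy. Amplitude universality for driven interfaces and directed polymers in random media. \emph{Phys. Rev. A} 45 (1992).
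\bibitem[MQR21]{MQR} K. Matetski, J. Quastel and D. Remenik. The KPZ fixed point. \emph{Acta Math.} 227 (2021).
\bibitem[MFQR13]{MFQR} G. Moreno Flores, J. Quastel and D. Remenik. Endpoint distribution of directed polymers in $1+1$ dimensions. \emph{Comm. Math. Phys.} 317 (2013). arXiv:1106.2716.
\bibitem[NP95]{NP} C. Newman and M. Piza. Divergence of shape fluctuations in two dimensions. \emph{Ann. Probab.} 23 (1995).
\bibitem[Pr\'e73]{P} A. Pr\'ekopa. On logarithmic concave measures and functions. \emph{Acta Sci. Math. (Szeged)} 34 (1973).
\bibitem[QS23]{QS} J. Quastel and S. Sarkar. Convergence of exclusion processes and the KPZ equation to the KPZ fixed point. \emph{J. Amer. Math. Soc.} 36 (2023).
\bibitem[Rai00]{Rai} E. Rains. A mean identity for longest increasing subsequence problems. Preprint, 2000.
\bibitem[Ran23]{Ran} J. Ransford. Universality of directed polymers in the intermediate disorder regime. arXiv:2304.04871.
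\bibitem[Sep12]{S} T. Sepp\"al\"ainen. Scaling for a one-dimensional directed polymer with boundary conditions. \emph{Ann. Probab.} 40 (2012).
\bibitem[Vir20]{V} B. Vir\'ag. The heat and the landscape I. arXiv:2008.07241.
\bibitem[WA90]{WA} J. Wehr and M. Aizenman. Fluctuations of extensive functions of quenched random couplings. \emph{J. Stat. Phys.} 60 (1990).
\bibitem[Wu23]{W} X. Wu. The KPZ equation and the directed landscape. arXiv:2301.00547.
\bibitem[Zha25]{Z} X. Zhang. Convergence from the log-gamma polymer to the directed landscape. arXiv:2505.05685.
\end{thebibliography}

\end{document}
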